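# Complex multiplicative cascades beyond the tree: the phase diagram on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A complex multiplicative cascade sums products of independent complex weights over the paths of a tree. It has three phases, and it is the mean field version of the same sum over the directed paths of $\mathbb N\times\mathbb Z^d$. We obtain the phase diagram of the lattice model for real or complex weights with a bounded density and finite moments. No smallness assumption is made. The free energy exists almost surely, and exactly one of three regimes holds: a coherent phase, a glassy phase, or an interference phase with a central limit theorem. When $d\le2$, only the glassy phase occurs. In that phase, under a mild support condition, the sign or argument of the sum becomes uniformly distributed along a set of times of density one. For these weights, the sign-ordered phase of Nguyen, Spivak and Shklovskii therefore exists neither in dimension $1+1$ nor in dimension $2+1$.

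## 1. Introduction

### 1.1. Foreword about cascades and interference

Barral, Jin and Mandelbrot [2] studied multiplicative cascades with real or complex weights. Depending on the law of the weights, the cascade converges to a nontrivial limit, degenerates or diverges, or obeys a central limit theorem after normalization. Boundary cases are treated in [12], and a Gaussian counterpart in [14].

As noted in [2], these behaviors match the three phases of directed polymers with complex weights on a tree. The phases were predicted by Cook and Derrida [6] and established by Derrida, Evans and Speer [7]; see also [15]. In phase I the sum grows like its mean. In phase II a few paths dominate. In phase III the paths add up incoherently and the sum grows like its standard deviation.

In this theory the tree is a solvable substitute for a lattice, where paths can separate and meet again. The lattice sum was introduced by Nguyen, Spivak and Shklovskii [16] as the tunneling amplitude of an electron in a disordered insulator. Two questions arise. Which mean field phases survive in finite dimension? Can the sum keep a preferred sign, or a preferred argument, at long distances?

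### 1.2. Some earlier work on the lattice

For positive weights much is known. The quenched free energy is strictly smaller than the annealed one when $d=1$ [5] and $d=2$ [13]. When $d\ge3$, Junk and Lacoin [10] proved that equality of the two is equivalent to nondegeneracy of the natural martingale. Its moment exponent is then at least $1+2/d$, a bound first obtained by Junk [9]. These proofs rely on positivity.

For complex weights, a replica computation predicts five phases [8], and [15] raises the question of the lattice phase diagram. We know of no published proof that the free energy exists.

The sign-ordered phase proposed in [16] has been debated since 1985. Kim and Huse [11] and Baldwin, Laumann and Spivak [1] argue that it is absent in dimension $1+1$. In dimension $2+1$, the simulations of [1] indicate that it is present. Those authors leave open the alternative that it is destroyed on time scales too long to observe.

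### 1.3. Results for complex lattice cascades

We prove that the free energy exists (Theorem 2.1). Comparing it with the growth of the moments leaves exactly three possibilities, and only phase II is possible when $d\le2$ (Theorem 2.2).

We then give a limit theorem for each phase. Off one critical surface, phase I is necessary and sufficient for convergence in mean of the martingale (Theorem 2.3). In phase II the argument equidistributes (Theorem 2.4). In phase III a central limit theorem holds (Theorem 2.5).

### 1.4. Organization of the paper

Section 2 contains the construction and the statements. Theorems 2.1–2.3 are proved in Section 3, and Theorems 2.4 and 2.5 in Section 4.

### 1.5. Definitions

The field $\mathbb K$ is $\mathbb R$ or $\mathbb C$. For $f:\mathbb Z^d\to\mathbb K$ and $s>0$, let $\|f\|_s=(\sum_x|f(x)|^s)^{1/s}$. Norms of random variables are written $\|\cdot\|_{L^q}$. The positive constants $c,C$ may change from line to line.

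A sequence converges *in density* if it converges along a set of integers of natural density one. A bounded nonnegative sequence tends to $0$ in density if and only if its Cesàro means tend to $0$. Countably many convergences in density hold along a common set.

## 2. Construction of lattice cascades and main results

### 2.1. Construction

Let $p$ be a symmetric probability on $\{-1,0,1\}^d$ whose support spans $\mathbb R^d$, for instance the step law of the simple random walk. Let $p_k$ be its $k$th convolution power. Let $\xi(k,x)$, $k\ge1$, $x\in\mathbb Z^d$, be independent copies of a weight $\xi$. The family $\xi(k,\cdot)$ is called *layer $k$*. We always assume:

**(A)** $\xi$ has a bounded density with respect to Lebesgue measure on $\mathbb K$, and $\mathbb E|\xi|^q<\infty$ for all $q>0$.

With $x_0=0$, define
$$Z_n=\sum_{x_1,\dots,x_n}\ \prod_{k=1}^n p(x_k-x_{k-1})\,\xi(k,x_k).$$
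Set
$$m=\mathbb E\xi,\qquad \sigma^2=\mathbb E|\xi-m|^2,\qquad \kappa=\frac{\sigma^2}{|m|^2}\sum_{k\ge1}p_{2k}(0)\in(0,\infty].$$

Let $P(x,y)=p(y-x)$, and let $D_k$ be the diagonal matrix with entries $\xi(k,\cdot)$. For $i<j$ put
$$K_{i,j}=PD_{i+1}P\cdots D_{j-1}P,\qquad F_n=K_{0,n}(0,\cdot),\qquad M_n=\|F_n\|_\infty .$$
The matrix $K_{i,j}$ involves only the layers strictly between $i$ and $j$. We have
$$F_{n+l}=F_nD_nK_{n,n+l},\qquad Z_n=\sum_xF_n(x)\xi(n,x).\tag{2.1}$$

### 2.2. The free energy and the three phases

**Theorem 2.1 (Free energy).** *There is $\gamma\in\mathbb R$ such that $n^{-1}\log|Z_n|\to\gamma$ almost surely and in $L^1$. For every $s\ge0$, the limit $\Lambda(s)=\lim n^{-1}\log\mathbb E|Z_n|^s$ exists and is finite.*

The function $\Lambda$ is convex and $\Lambda(s)\ge s\gamma$. Define
$$\alpha=\sup\{s\ge0:\Lambda(s)=s\gamma\}\in[0,\infty].$$
Then $\Lambda(s)=s\gamma$ exactly when $s\le\alpha$.

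**Theorem 2.2 (Phase diagram).**

(1) *Exactly one of the following holds.*

- **Phase I:** $\gamma=\log|m|$ *and* $\alpha\ge1+2/d$.
- **Phase II:** $\alpha=0$.
- **Phase III:** $\gamma>\log|m|$, $\alpha\ge2+4/d$, *and $\gamma$ is the unique solution of*
$$\sigma^2\sum_{k\ge1}|m|^{2k-2}p_{2k}(0)e^{-2k\gamma}=1.\tag{2.2}$$

(2) *If $d\le2$, phase II holds for every law satisfying* (A).

### 2.3. Strong convergence

**Theorem 2.3 (Phase I).** *Suppose that $m\neq0$ and $\kappa\ne1$. The martingale $Z_n/m^n$ is uniformly integrable if and only if phase I holds. In that case it converges almost surely, and in $L^s$ for some $s>1$, to a limit which is almost surely nonzero.*

### 2.4. Equidistribution and weak convergence

For phase II we use one more assumption.

**(B)** The variable $\log|\xi|$ is not essentially bounded. If $\mathbb K=\mathbb R$, then $\xi$ takes both signs.

Both assumptions hold for nondegenerate Gaussian weights of any mean and variance. They also hold for $e^{X+iY}$, with $X,Y$ independent nondegenerate Gaussian variables.

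**Theorem 2.4 (Phase II).** *Suppose that* (B) *and phase II hold. Then $Z_n/|Z_n|$ converges in law, in density, to the uniform distribution on $\{z\in\mathbb K:|z|=1\}$.*

**Theorem 2.5 (Phase III).** *In phase III, $Z_n/\|F_n\|_2$ converges in law, in density, to a centered Gaussian variable on $\mathbb K$ of variance $\sigma^2/(1-|m|^2e^{-2\gamma})$. If $\mathbb K=\mathbb C$, the limit is rotation invariant.*

**Corollary 2.1.** *Under* (A) *and* (B), *the sign or argument of $Z_n$ equidistributes in density whenever phase I fails. In particular, this always happens when $d\le2$.*

**Remark 2.1.** All three phases occur.

(1) If $d\ge3$ and $\kappa<1$, the martingale is bounded in $L^2$, so phase I holds. For real weights with $m>0$ and $\sigma/m$ small, its limit is positive with probability close to one. Sign order is thus possible exactly when $d\ge3$.

(2) If $\mathbb E|\xi|^s\sum_xp(x)^s<|m|^s$ for some $s\in(0,1)$, then $\gamma<\log|m|$, so phase II holds.

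(3) Take the simple random walk and a rotation invariant complex weight. In the expansion of $\mathbb E|Z_n|^4$, the two conjugated paths must occupy the same sites as the other two paths $S,S'$. At step $k$, an exchange or a collision requires $|S_k-S'_{k-1}|=1$. The number $N$ of such steps is geometric, and its mean tends to $1$ as $d\to\infty$. Hence $\mathbb E|Z_n|^4/(\mathbb E|Z_n|^2)^2\le\mathbb E\,C^N<\infty$ for large $d$, where $C$ depends only on $\xi$. The Paley–Zygmund inequality then gives phase III.

**Remark 2.2.** The two-valued weights simulated in [1] do not satisfy (A). They satisfy (A) and (B) after adding an arbitrarily small independent Gaussian variable. For these weights, Corollary 2.1 establishes the alternative left open in [1].

We do not treat laws with atoms or complex weights of constant modulus. We also leave open the case $\kappa=1$ of Theorem 2.3, convergence along all integers in Theorems 2.4 and 2.5, and the existence of further transitions inside phase II.

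## 3. Proofs of Theorems 2.1, 2.2 and 2.3

### 3.1. A small ball estimate

As in [7, 15], continuity of the law is what controls cancellations. We use it one layer at a time.

**Lemma 3.1.** *Let $X=z+\sum_iz_i\xi_i$ be a nonzero affine function of finitely many independent weights, with coefficients in $\mathbb K$. With constants independent of $X$,*
$$\mathbb P(|X|\le r\|X\|_{L^2})\le Cr^{1/2},\qquad \|X\|_{L^q}\le C_q\|X\|_{L^2}.$$
*Consequently $\log|X|-\log\|X\|_{L^2}$ is uniformly bounded in each $L^q$. Moreover, there is $c_0\in(0,1)$ such that, for all $i$,*
$$\mathbb P(|X|\ge c_0|z_i|)\ge\tfrac12,\qquad \mathbb E|X|^s\ge\tfrac12|c_0z_i|^s,\qquad \mathbb E\log|X|\ge\log|z_i|-C.\tag{3.1}$$

*Proof.* Assume $\|X\|_{L^2}=1$, and let $v^2=\sigma^2\sum|z_i|^2$ be the variance of $X$. Write $\mathcal M$ for the essential supremum of a density. By [4], independent vectors in $\mathbb R^D$ satisfy $\mathcal M(\sum X_i)^{-2/D}\ge c\sum \mathcal M(X_i)^{-2/D}$. Hence $\mathbb P(|X|\le r)\le Cr/v$, which suffices when $v\ge r^{1/2}$. When $v<r^{1/2}\le1/2$, we have $|\mathbb EX|\ge\sqrt3/2$, and Chebyshev's inequality gives the bound $Cr$.

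The moment bound follows from the Marcinkiewicz–Zygmund inequality. The remaining claims follow because $\|X\|_{L^2}\ge\sigma|z_i|$. ∎

### 3.2. Proof of Theorem 2.1

Let $X$ be $Z_n$, or $F_n(x)$ with $p_n(x)>0$. It is affine in each layer. By Lemma 3.1 and induction, $\log|X|$ has all moments.

Write $\mathbb E_j$ for integration over layer $j$ alone. Lemma 3.1 bounds $\log|X|-\mathbb E_j\log|X|$ in $L^q$. The same bound holds for the increments of the Doob martingale of $\log|X|$. Burkholder's inequality gives
$$\big\|\log|X|-\mathbb E\log|X|\big\|_{L^q}\le C_q\sqrt n.\tag{3.2}$$

In $F_{n+l}(x+y)$, the coefficient of $\xi(n,x)$ is $F_n(x)K_{n,n+l}(x,x+y)$. By (3.1),
$$\mathbb E\log|F_{n+l}(x+y)|\ge\mathbb E\log|F_n(x)|+\mathbb E\log|F_l(y)|-C.$$
The same inequality holds with $\log\mathbb E|\cdot|^s$ in place of $\mathbb E\log|\cdot|$. Both quantities are at most linear in $n$. Fekete's lemma therefore provides finite limits
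$$\gamma=\lim n^{-1}\max_x\mathbb E\log|F_n(x)|,\qquad \Lambda(s)=\lim n^{-1}\max_x\log\mathbb E|F_n(x)|^s .$$
Taking $l=n$, $y=-x$ and using symmetry, we obtain for even $h$
$$\mathbb E\log|F_h(0)|=h\gamma+o(h),\qquad \log\mathbb E|F_h(0)|^s=h\Lambda(s)+o(h).\tag{3.3}$$

The support of $F_n$ has at most $(2n+1)^d$ points. Thus (3.2) with $q>2d$ gives $\mathbb E\log M_n=n\gamma+o(n)$. Also $\mathbb EM_n^s$ and
$$\Phi_n(s):=\sum_x\mathbb E|F_n(x)|^s$$
both equal $e^{n\Lambda(s)+o(n)}$.

Finally, $\sigma M_n\le(\mathbb E_n|Z_n|^2)^{1/2}\le Cn^dM_n$, so Lemma 3.1 transfers these asymptotics to $Z_n$. Almost sure and $L^1$ convergence follow from (3.2) with $q=4$. ∎

**From now on we assume $\gamma=0$.** This amounts to replacing $\xi$ by $e^{-\gamma}\xi$, which changes neither $\alpha$, $\kappa$ nor the phase.

### 3.3. A bound on the whole field

The next proof counts the places from which a high peak can be reached in logarithmic time. For positive weights, this idea is due to Junk and Lacoin [9, 10].

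**Proposition 3.1.** *If $0<\alpha<\beta<\infty$, then for all $\lambda>0$,*
$$\mathbb P\Big(\sum_{k\ge1}\sum_x|F_k(x)|^\beta>\lambda^\beta\Big)\le C\lambda^{-\alpha}.$$

*Proof.* **Step 1: upper bound on peaks.** Let $M_*=\sup_kM_k$. We claim that
$$\mathbb P(M_*>u)\le Cu^{-\alpha}.\tag{3.4}$$
Put $\tau=\inf\{k:M_k>u\}$ and $\mu_n=\mathbb E\max_{k\le n}M_k^\alpha$. On $\{\tau=k\}$, choose $x$ with $|F_k(x)|>u$. Then choose $j\le n$ and $y$ maximizing $|K_{k,k+j}(x,y)|$. Neither the event nor these choices involve layer $k$. Applying (3.1) to $F_{k+j}(y)$ in that layer gives
$$\mu_{N+n}\ge cu^\alpha\,\mathbb P(\tau\le N)\,\mu_n.$$
Since $\Lambda(\alpha)=0$, we have $\mu_n=e^{o(n)}$. Hence $cu^\alpha\mathbb P(\tau\le N)\le1$ for every $N$, which proves (3.4).

**Step 2: lower bound on peaks.** Fix $\alpha<s<\beta'<\beta$. We claim that for every $u\ge2$ there is $t\le C\log u$ with
$$\mathbb P(M_t>u)\ge cu^{-\beta'}.\tag{3.5}$$
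There are pairs $(t_0,u_0)$, with $u_0$ arbitrarily large, such that $\mathbb P(M_{t_0}>u_0)\ge u_0^{-s}$. Otherwise $(M_t)$ would be bounded in $L^{s'}$ for $\alpha<s'<s$, contradicting $\Lambda(s')>0$.

Restarting from the maximum and using (3.1), as in Step 1, gives
$$\mathbb P\big(M_{jt_0}>(c_0u_0)^j\big)\ge(u_0^{-s}/2)^j.$$
For $u_0$ large, this is at least $(c_0u_0)^{-j\beta'}$. Taking the smallest $j$ with $(c_0u_0)^j\ge u$ proves (3.5).

**Step 3: counting.** Let $N(v)=\#\{(k,x):|F_k(x)|>v\}$. If $q=\mathbb P(M_t>u)>0$, we claim that
$$\mathbb P\big(N(v)\ge1/q\big)\le Ct^{d+1}(uv)^{-\alpha}.\tag{3.6}$$
Fix a residue class $\Gamma$ of space-time modulo $2t$ in each coordinate. Order its reachable points by time, then lexicographically. Let $N_\Gamma$ count the points of $\Gamma$ where $|F_k(x)|>v$, and put $L=\lceil1/(4q)\rceil$.

For $z=(k,x)\in\Gamma$, let $A_z$ be the event that $z$ is among the first $L$ such points. Define
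$$S_z=\{\max_y|K_{k,k+t}(x,y)|>u\},\qquad G_z=A_z\cap S_z\cap\{M_{k+t}>c_0uv\}.$$
The event $A_z$ involves the layers before $k$, and $S_z$ those after $k$. By (3.1), $\mathbb P(G_z)\ge\frac q2\mathbb P(A_z)$.

If $z<z'$, then $S_{z'}$ is independent of $(A_z,S_z,A_{z'})$. At most $L$ of the events $A_z$ occur, so
$$\sum_{z<z'}\mathbb P(G_z\cap G_{z'})\le q^2(L-1)\sum_z\mathbb P(A_z)\le\frac q4\sum_z\mathbb P(A_z).$$
Bonferroni's inequality yields $\mathbb P(M_*>c_0uv)\ge\frac q4\mathbb E\min(N_\Gamma,L)$. Summing over the classes and using (3.4), we get $\mathbb E\min(qN(v),1/4)\le Ct^{d+1}(uv)^{-\alpha}$. This implies (3.6).

**Step 4: summation.** Choose $\varepsilon>0$ with $(1+\varepsilon)\beta'<\beta$. For $i\ge1$, apply (3.5) and (3.6) with $v_i=\lambda2^{-i}$ and $u=2^{i(1+\varepsilon)}$. Outside an event of probability at most $C\lambda^{-\alpha}\sum_ii^{d+1}2^{-i\varepsilon\alpha}$, we have $M_*\le\lambda$ and $N(v_i)\le C2^{i(1+\varepsilon)\beta'}$ for all $i$. In that case
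$$\sum_{k,x}|F_k(x)|^\beta\le\sum_i(2v_i)^\beta N(v_i)\le C\lambda^\beta.\qquad∎$$

The polynomial growth of the lattice now enters. For $s<\alpha<\beta$, Hölder's inequality and Proposition 3.1 give
$$\sum_{k\le n}\Phi_k(s)\le Cn^{(d+1)(1-s/\beta)}.$$
Letting $s\uparrow\alpha$ and $\beta\downarrow\alpha$, we obtain the following test.

**Lemma 3.2.** *Suppose that $0<\alpha<\infty$. Let $e$ be a continuous function such that $\sum_{k\le n}\Phi_k(s)\ge c_sn^{e(s)}$ for all large $n$ and all $s<\alpha$ close to $\alpha$. Then $e(\alpha)\le0$.*

### 3.4. Proof of Theorem 2.2

We start with two identities. Put $\widetilde D_k=D_k-m$. Expanding up to the first centered layer gives
$$F_{n+l}=\sum_{j=0}^{l-1}m^jF_nP^j\widetilde D_{n+j}K_{n+j,n+l}+m^lF_nP^l.\tag{3.7}$$
Expanding in all the centered weights shows that $g_k(x):=\mathbb E|F_k(x)|^2$ is a renewal function:
$$\sigma^2g=\sum_{r\ge1}w^{*r},\qquad w(k,x)=\sigma^2|m|^{2k-2}p_k(x)^2.\tag{3.8}$$
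The convolution is in space and time. In particular, $\Lambda(2)>0$ if the total mass of $w$ exceeds $1$.

**(1)** Assume $\alpha>0$. For $s\le\min(\alpha,1)$, (2.1) gives the fractional moment bound of [5],
$$\Phi_{n+l}(s)\le\mathbb E|\xi|^s\,\Phi_n(s)\Phi_l(s).$$
Since $\Phi_n(s)=e^{o(n)}$, it follows that $\mathbb E|\xi|^s\Phi_l(s)\ge1$ for every $l$. Lemma 3.2 with $e=1$ excludes $\alpha\le1$. Thus $\Lambda(1)=0$, and $\mathbb EZ_n=m^n$ implies $|m|\le1$.

*Case $|m|=1$.* For $s>1$,
$$\Phi_k(s)\ge\sum_x|\mathbb EF_k(x)|^s=\sum_xp_k(x)^s\ge ck^{-d(s-1)/2}.$$
Lemma 3.2 gives $\alpha\ge1+2/d$. This is phase I.

*Case $|m|<1$.* Suppose that $\alpha\le2$, and take $s\in(1,\alpha)$. Put $\phi_n=\Phi_n(s)^{1/s}$ and $\phi_0=1$. For independent centered variables, the von Bahr–Esseen inequality states that $\mathbb E|\sum X_i|^s\le C\sum\mathbb E|X_i|^s$. Apply it in layer $n+j$ to the $j$th term of (3.7). Since $P$ contracts $\ell^s$, Minkowski's inequality gives
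$$\phi_{n+l}\le\phi_n\cdot C\sum_{j=0}^l|m|^j\phi_{l-j}.$$
As $\phi_n=e^{o(n)}$, the last factor is at least $1$ for every $l$. Summing over $l$ gives $\sum_{k\le n}\phi_k\ge cn$, and then $\sum_{k\le n}\Phi_k(s)\ge cn$ by Hölder's inequality. This contradicts Lemma 3.2. Hence $\alpha>2$ and $\Lambda(2)=0$.

The measure $w$ has exponential tails. If its mass were less than $1$, then $\Phi_k(2)$ would decay exponentially. So its mass is $1$, which is (2.2).

The random walk with step law $w$ is centered in space. By the law of large numbers and Kolmogorov's inequality, with probability at least $1/2$ it makes $cn$ visits to $\{n<k\le2n,\ |x|\le C\sqrt n\}$. By (3.8) and Hölder's inequality, for $s\ge2$,
$$\sum_{n<k\le2n}\Phi_k(s)\ \ge\sum_{n<k\le2n}\sum_xg_k(x)^{s/2}\ \ge\ cn^{1-d(s-2)/4}.\tag{3.9}$$
Lemma 3.2 gives $\alpha\ge2+4/d$. This is phase III.

**(2)** Let $d\le2$. In phase I we would have $\alpha\ge2$, hence $\Lambda(2)=0$. But $w$ would have infinite mass, by recurrence.

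In phase III we would have $\Lambda(4)=0$. Let $\mathcal F_k$ be generated by the layers up to $k$, and put $X=|F_n(x)|^2$. For $1\le k<n$,
$$\mathbb E[X\mid\mathcal F_{k-1},\xi(k,y)]=|F_k(y)|^2g_{n-k}(x-y)\,|\xi(k,y)|^2+\operatorname{Re}\big(z\,\xi(k,y)\big)+z',$$
where $z,z'$ are $\mathcal F_{k-1}$-measurable. By (A), $|\xi|^2$ is at positive $L^2$ distance from the real affine functions of $\xi$. So the conditional variance of this expression given $\mathcal F_{k-1}$ is at least $c|F_k(y)|^4g_{n-k}(x-y)^2$.

After subtracting $\mathbb E[X\mid\mathcal F_{k-1}]$, these variables are the projections of $X$ on mutually orthogonal subspaces indexed by $(k,y)$. Bessel's inequality, summed over $x$, gives
$$\Phi_n(4)\ge c\sum_{k=1}^{n-1}\Phi_k(4)\,\|g_{n-k}\|_2^2.$$
By (3.9), $\sum_k\|g_k\|_2^2=\infty$. Hence $\Phi_n(4)$ grows exponentially, a contradiction. ∎

### 3.5. Proof of Theorem 2.3

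Put $W_n=Z_n/m^n$. If $(W_n)$ is uniformly integrable, its limit has mean $1$. Hence $\gamma=\log|m|=\Lambda(1)$, and phase I holds.

Conversely, assume phase I, so that $|m|=1$. The sum of the conditional variances of $(W_n)$ is $Q=\sigma^2\sum_k\|F_k\|_2^2$, and $w$ has mass $\kappa$. If $\kappa<1$, then $\mathbb EQ<\infty$ by (3.8). If $\kappa>1$, then $1<\alpha<2$, and Proposition 3.1 with $\beta=2$ gives $\mathbb EQ^{s/2}<\infty$ for $s<\alpha$. In both cases we conclude by the martingale inequality $\mathbb E\sup_n|W_n-1|^s\le C\,\mathbb EQ^{s/2}$, valid for $s\le2$.

The limit satisfies $mW=\sum_xp(x)\xi(1,x)W^{(x)}$, where the shifted limits $W^{(x)}$ are independent of layer $1$. By (A), up to a null set, $W=0$ if and only if all the $W^{(x)}$ in this sum vanish. Iterating shows that $\{W=0\}$ is a tail event. Since $\mathbb EW=1$, it has probability $0$. ∎

## 4. Proofs of Theorems 2.4 and 2.5

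Sections 4.1–4.5 assume (B) and phase II. Thus $\Lambda(s)>0$ for every $s>0$. We shall show that resampling several distant layers multiplies $Z_n$ by nearly independent factors, each of which partly randomizes the argument.

For $1\le k\le n$, write
$$Z_n=\sum_xa(x)\xi(k,x),\qquad a(x)=a_{k,n}(x)=F_k(x)B_{k,n}(x).$$
Here $B_{k,n}(x)$ is the sum over the paths from $(k,x)$ to time $n$. It involves only the layers after $k$.

Take $(k,n)$ uniform in $\{1\le k\le n\le N\}$, independently of the weights. Fix a free ultrafilter. For bounded random variables, let $\mathbf E$ and $\mathbf P$ denote the limits of expectations and probabilities as $N\to\infty$ along it. All conditioning is done before taking this limit. The shift $k\mapsto k+1$ preserves $\mathbf E$.

A family of variables $X$ is *tight* if $\mathbf P(|X|>\lambda)\to0$ as $\lambda\to\infty$, uniformly over the family.

### 4.1. Localization

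**Lemma 4.1.** *For every $s>0$, the ratio $\|a\|_s/\|a\|_\infty$ is tight.*

*Proof.* We compare increments of the free energy, in the spirit of [3]. Let $h$ be large and even. Take a new layer $\xi'$ and an independent copy $K'$ of $K_{0,h}$. Then
$$\tilde a(y)=B_{k,n}(y)\sum_xF_k(x)\xi'(x)K'(x,y)$$
has the law of $a_{k+h,n+h}$.

Condition on $F_k$ and $B_{k,n}$. On the support of $a$, put $R_y=\tilde a(y)/a(y)$ and $\varpi(y)=|a(y)|^s/\|a\|_s^s$. Then
$$\|\tilde a\|_s^s/\|a\|_s^s\ \ge\ \Sigma:=\sum_y\varpi(y)|R_y|^s.$$
The coefficient of $\xi'(y)$ in $R_y$ is $K'(y,y)$, which has the law of $F_h(0)$. By Jensen's inequality, $\log\Sigma\ge s\sum_y\varpi(y)\log|R_y|$. Lemma 3.1 and (3.3) therefore give
$$\mathbb E\log\Sigma\ge-\varepsilon_hh,\qquad \|\log^-\Sigma\|_{L^2}\le C_h,$$
with deterministic $\varepsilon_h\to0$.

By (3.1) and (3.3), there is $L=L(h)$ such that $\mathbb E\min(|R_y|^s,L)\ge2e^{h\Lambda(s)/2}$ for all $y$. The variables $R_y$ have range of dependence at most $2h$. So the variance of $\sum_y\varpi(y)\min(|R_y|^s,L)$ is at most $C_h\max\varpi$. Consequently there is $\delta_h>0$ such that $\mathbb E\log\Sigma\ge h\Lambda(s)/3$ whenever $\max\varpi\le\delta_h$.

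With $\Psi(k,n)=\mathbb E\log\|a_{k,n}\|_s^s$, we have shown that
$$\Psi(k+h,n+h)-\Psi(k,n)\ge\tfrac13h\Lambda(s)\,\mathbb P(\max\varpi\le\delta_h)-\varepsilon_hh.$$
Lemma 3.1 gives $\Psi(k,n)=s\,\mathbb E\log|Z_n|+O(\log n)=o(n)$, uniformly in $k$. When summed over $1\le k\le n\le N$, the left side therefore telescopes to $o(N^2)$. Hence $\mathbf P(\max\varpi\le\delta_h)\le3\varepsilon_h/\Lambda(s)$. Let $h\to\infty$. ∎

### 4.2. Resampling finitely many layers

Let $\xi'$ now be an independent copy of the whole environment. For a set $J$ of layers, $X^J$ denotes $X$ computed with those layers taken from $\xi'$. Let $\mathbb E_J$ and $\mathbb P_J$ denote integration over the layers in $J$.

Suppose that $|J|\le t$ and $k\notin J$, and put $b(x)=\mathbb E_J|a(x)|$. There is $C_0\ge2$, depending only on the law of $\xi$, such that for all $A\subset\mathbb Z^d$, $s\in(0,1]$ and $r>0$,
$$\mathbb P_J\big(\|a1_A\|_s<rC_0^{-t}\|b1_A\|_s\big)\le r^{1/4}.\tag{4.1}$$

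To see this, write $[X]_J=(\mathbb E_J|X|^{-1/4})^{-4}$. Lemma 3.1 gives $\mathbb E_j|X|\le C_0[X]_{\{j\}}$ when $X$ is affine in layer $j$. The reverse Minkowski inequality gives $\mathbb E_j[X]_J\le[\mathbb E_j|X|]_J$ for $j\notin J$. By induction, $b(x)\le C_0^t[a(x)]_J$. The reverse Minkowski inequality, now in the variable $x$, gives $\|b1_A\|_s\le C_0^t\big[\|a1_A\|_s\big]_J$. Markov's inequality yields (4.1).

Put $\pi(x)=|a(x)|/\|a\|_1$, and define the set of *heavy* sites by $H_\delta=\{x:\pi(x)\ge\delta\}$.

**Lemma 4.2.** *Fix $t$. The following hold uniformly over the sets $J=k+I$ with $I\subset\mathbb Z\setminus\{0\}$ and $|I|\le t$.*

(1) *The ratio $\|a^J\|_1/\|a\|_1$ and its inverse are tight.*

(2) *As $\delta\to0$, $\sum_{x\notin H_\delta}|a^J(x)|/\|a\|_1\to0$ in probability.*

(3) *For each $\delta$, $\max_{x\in H_\delta}\|a\|_1/|a^J(x)|$ is tight.*

*Proof.* Given the layers outside $J$, the vectors $a$ and $a^J$ have the same law. By Markov's inequality and (4.1), $\|a\|_1/\|b\|_1$ and its inverse are tight. This proves (1). By (4.1) and Lemma 4.1, $\|b\|_{1/2}/\|b\|_1$ is tight as well.

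Let $A_\theta=\{x:b(x)\ge\theta\|b\|_1\}$, a set of at most $1/\theta$ points. We have
$$\sum_{x\notin A_\theta}b(x)\le(\theta\|b\|_1\|b\|_{1/2})^{1/2}.$$
So the relative masses of $a$ and $a^J$ outside $A_\theta$ tend to $0$ in probability as $\theta\to0$. For fixed $\theta$, (4.1) applied to singletons shows that $\|b\|_1/\min_{A_\theta}|a|$ and $\|b\|_1/\min_{A_\theta}|a^J|$ are tight.

Thus, given $\theta$, we have $A_\theta\subset H_\delta$ with high probability for small $\delta$. This proves (2). Given $\delta$, we have $H_\delta\subset A_\theta$ with high probability for small $\theta$. This proves (3). ∎

From now on, $j_1,j_2,\dots$ are uniform in $\{k+1,\dots,k+\ell\}$, independent of each other and of the weights. For fixed $t$, put $J=\{j_1,\dots,j_t\}$. We discard the event that two of these indices coincide, whose probability vanishes as $\ell\to\infty$.

We write $X\to0$ if $\lim_{\ell\to\infty}\mathbf P(|X|>\varepsilon)=0$ for every $\varepsilon>0$, and $X\approx Y$ if $X/Y-1\to0$. A statement holds *for heavy sites* if, for each $\delta$, it holds uniformly over $H_\delta$. Finally, let
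$$r_j(x)=a^{\{j\}}(x)/a(x),$$
and list the sites as $x_1,x_2,\dots$ in decreasing order of $|a|$, with a fixed rule for ties.

### 4.3. Factorization at a heavy site

**Lemma 4.3.** *For heavy sites, $a^J(x)/a(x)\approx\prod_{i\le t}r_{j_i}(x)$.*

*Proof.* We first treat $t=2$. Define
$$\Delta_{i,j}(X)=\min\Big(1,\Big|\frac{X^{\{k+i,k+j\}}\,X}{X^{\{k+i\}}X^{\{k+j\}}}-1\Big|\Big).$$
Since $a(x)=F_k(x)B_{k,n}(x)$, we have $\Delta_{i,j}(a(x))=0$ when $i<0<j$. We shall transfer this identity to pairs of layers on the same side of $k$.

**Step 1: forcing the paths through one site.** Fix $\delta$, a rank $\nu\le1/\delta$, and $\varepsilon>0$. By (B), there is $u_0>0$ with the following property: for each $\theta>0$, some $u\ge u_0$ satisfies both $\mathbb P(|\xi|\ge u)>0$ and $\mathbb P(|\xi|\le\theta u)>0$. For $L\ge\nu$, let
$$G=\{|\xi(k,x_\nu)|\ge u\}\cap\bigcap_{i\le L,\ i\ne\nu}\{|\xi(k,x_i)|\le\theta u\}.$$
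Given all other layers and $\xi'$, this event has a constant probability $\rho>0$. On $G$, for any set $I$ of layers not containing $k$,
$$\Big|\frac{Z_n^I}{\xi(k,x_\nu)}-a^I(x_\nu)\Big|\le\theta\|a^I\|_1+u_0^{-1}\sum_{i>L}|a^I(x_i)\xi(k,x_i)|.$$
The sites $x_i$ with $i>L$ lie outside $H_{1/L}$, and conditioning on $G$ does not affect their weights.

Let $f$ be the indicator of $G\cap\{x_\nu\in H_\delta\}$. By Lemma 4.2, we can choose $L$ large and $\theta$ small so that, for all distinct nonzero $i,j$,
$$\mathbf E\big[f\,|\Delta_{i,j}(Z_n)-\Delta_{i,j}(a(x_\nu))|\big]\le\varepsilon\rho.\tag{4.2}$$
The site $x_\nu$ is held fixed during the resampling. In particular,
$$\mathbf E[f\Delta_{i,j}(Z_n)]\le\varepsilon\rho\qquad\text{whenever }i<0<j.\tag{4.3}$$

**Step 2: sliding the pair.** The form $\langle X,Y\rangle=\mathbf E[XY]$ on bounded real variables defines, after quotient and completion, a Hilbert space. The shift $T$ in $k$ acts unitarily on it. By von Neumann's ergodic theorem, the averages of $T^{-i}f$ over intervals of growing length converge to an invariant element $\bar f$. The convergence is uniform in the position of the interval.

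Since $Z_n$ does not depend on $k$,
$$\mathbf E[f\Delta_{i,i+h}(Z_n)]=\langle T^{-i}f,\Delta_{0,h}(Z_n)\rangle.$$
Averaging over $-h<i<0$ and using (4.3) gives $\limsup_{h\to\infty}\langle\bar f,\Delta_{0,h}(Z_n)\rangle\le\varepsilon\rho$.

Now average over $1\le i\le\ell-h$, and then over $h$. The pairs with $\min(h,\ell-h)\le\sqrt\ell$ are negligible, so
$$\limsup_{\ell\to\infty}\mathbf E[f\Delta_{j_1-k,j_2-k}(Z_n)]\le\varepsilon\rho.$$
We use (4.2) again, integrate out layer $k$, and divide by $\rho$. This gives
$$\limsup_{\ell\to\infty}\mathbf E\big[1_{\{x_\nu\in H_\delta\}}\Delta_{j_1-k,j_2-k}(a(x_\nu))\big]\le2\varepsilon,$$
which proves the case $t=2$.

**Step 3: general $t$.** For $I\subset J$, the environment resampled on $I$ has the original law. By Lemma 4.2, sites that are heavy for $a$ are, with high probability, heavy for $a^I$ with a smaller threshold. Hence $a^{I\cup\{j,j'\}}(x)\,a^I(x)\approx a^{I\cup\{j\}}(x)\,a^{I\cup\{j'\}}(x)$ for distinct $j,j'\in J\setminus I$. The lemma follows by induction. ∎

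### 4.4. All heavy sites respond in the same way

On a tree, infinitely many competing states can evolve independently while their relative weights remain stationary, as in [17]. This requires exponentially many potential competitors. Lemma 4.1, which holds for arbitrarily small $s$, excludes it on the lattice.

**Lemma 4.4.** *For heavy sites $x,y$, we have $|r_{j_1}(x)|\approx|r_{j_1}(y)|$.*

*Proof.* Put $\psi_j(x)=\tanh\log|r_j(x)|$. We first show that
$$\lim_{\ell\to\infty}\mathbf E\sum_x\pi(x)\psi_{j_1}(x)=0.\tag{4.4}$$

Fix $s\le1/2$ and a large $t$. With $b=\mathbb E_J|a|$, let
$$A=\{x:b(x)\ge C_0^{-8t}\|b\|_s\}.$$
This set does not depend on the layers in $J$. It satisfies
$$|A|\le C_0^{8st},\qquad \sum_{x\notin A}b(x)\le C_0^{-4t}\|b\|_s.$$
Outside an event of probability $2C_0^{-t/4}$, Markov's inequality gives $\sum_{x\notin A}|a(x)|\le C_0^{-3t}\|b\|_s$, and (4.1) gives $\|b\|_s\le C_0^{2t}\|a\|_s$. By Lemma 4.1, $\mathbf E\,\pi(A^c)\to0$ as $t\to\infty$, uniformly in $\ell$.

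Take a third environment $\xi''$. Define $\tilde\psi_i(x)$ like $\psi_{j_i}(x)$, but with the layers of $J\setminus\{j_i\}$ taken from $\xi''$ in both the numerator and the denominator of $r_{j_i}(x)$. By Lemma 4.3, $\tilde\psi_i(x)-\psi_{j_i}(x)\to0$ for heavy sites.

Condition on $k,n$, the indices $j_i$, the layers outside $J$, and $\xi''$. Then $\tilde\psi_i(x)$ is an antisymmetric function of the two copies of layer $j_i$. So $\tilde\psi_1(x),\dots,\tilde\psi_t(x)$ are independent, centered and bounded by $1$. Hoeffding's bound gives
$$\mathbb E\max_{x\in A}\Big|\frac1t\sum_{i\le t}\tilde\psi_i(x)\Big|\le\Big(\frac{2\log(2C_0^{8st})}{t}\Big)^{1/2}.$$
The indices $j_i$ are exchangeable, and $\mathbf E\,\pi(H_\delta^c)\to0$ as $\delta\to0$. Therefore
$$\limsup_{\ell\to\infty}\Big|\mathbf E\sum_x\pi(x)\psi_{j_1}(x)\Big|\le(16s\log C_0)^{1/2}+o(1)\qquad(t\to\infty).$$
Letting $t\to\infty$ and then $s\to0$ proves (4.4).

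Write $j=j_1$ and $\pi'=|a^{\{j\}}|/\|a^{\{j\}}\|_1$. Exchanging the two copies of layer $j$ exchanges $\pi$ and $\pi'$, and changes the sign of $\psi_j$. By (4.4), the expectation of
$$\sum_x(\pi'-\pi)(x)\psi_j(x)=\frac{\|a\|_1}{2\|a^{\{j\}}\|_1}\sum_{x,y}\pi(x)\pi(y)\big(|r_j(x)|-|r_j(y)|\big)\big(\psi_j(x)-\psi_j(y)\big)$$
tends to $0$. Every term on the right is nonnegative. By Lemma 4.2, the inverse of the prefactor is tight, and so is $\log|r_j(x)|$ at heavy sites. The lemma follows. ∎

The next lemma passes from moduli to values.

**Lemma 4.5.** *For every $\varepsilon>0$ there is $\eta>0$ with the following property. Let $U,V$ be nonzero linear forms in finitely many independent weights, with $\mathbb P(||V/U|-1|>\eta)\le\eta$. Then $\mathbb P(|V/U-\theta|>\varepsilon)\le\varepsilon$ for some constant $\theta\in\mathbb K$ of modulus $1$.*

*Proof.* Consider a sequence of pairs with $\eta\to0$, normalized by $\|U\|_{L^2}=1$. By Lemma 3.1, $U$ and $V$ are bounded in every $L^q$. Hence $Q=|U|^2-|V|^2$ tends to $0$ in $L^2$.

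Use the orthonormal variables $e_0=1$ and $e_i=(\xi_i-m)/\sigma$. Write $U=\sum u_ie_i$, $V=\sum v_ie_i$ and $H_{ij}=u_i\bar u_j-v_i\bar v_j$. Then $Q-\mathbb EQ$ is the orthogonal sum of the terms
$$H_{ii}(|e_i|^2-1)+2\operatorname{Re}(H_{i0}e_i)\quad(i\ge1),\qquad 2\operatorname{Re}(H_{ij}e_i\bar e_j)\quad(1\le i<j).$$
By (A), each term vanishes almost surely only if its coefficients vanish. Equivalence of norms in finite dimension, applied term by term, gives
$$\sum_{(i,j)\ne(0,0)}|H_{ij}|^2\le C\operatorname{Var}Q\to0.$$
The block $(H_{ij})_{i,j\ge1}$ has rank at most $2$, so its trace tends to $0$. Since $\operatorname{tr}H=\mathbb EQ\to0$, also $H_{00}\to0$. Thus $\|v\|\to1$ and
$$\|u\|^4+\|v\|^4-2|\langle u,v\rangle|^2=\sum_{i,j}|H_{ij}|^2\to0.$$
It follows that $\|V-\theta U\|_{L^2}\to0$ for suitable $\theta$ of modulus $1$. Lemma 3.1 applied to $U$ finishes the proof. ∎

### 4.5. Proof of Theorem 2.4

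Let $\chi(z)=z/|z|$ if $\mathbb K=\mathbb R$. If $\mathbb K=\mathbb C$, let $\chi(z)=(z/|z|)^h$ for an arbitrary integer $h\neq0$. It suffices to show that $\mathbb E\chi(Z_n)\to0$ in density.

Given the original environment, $r_j(x_1)$ and $r_j(x)$ are linear forms in $\xi'(j,\cdot)$. Lemmas 4.4 and 4.5 give numbers $\theta_j(x)$ of modulus $1$ such that, for heavy sites,
$$r_{j_i}(x)\approx\theta_{j_i}(x)\,r_{j_i}(x_1).$$
These numbers involve neither $\xi'$ nor layer $k$. Put
$$R=\prod_{i\le t}r_{j_i}(x_1),\qquad \hat a(x)=a(x)\prod_{i\le t}\theta_{j_i}(x),\qquad \hat Z=\sum_x\hat a(x)\xi(k,x).$$
Lemmas 4.2 and 4.3 give $\|a^J-R\hat a\|_1/\|a\|_1\to0$. Markov's inequality in layer $k$ then gives $(Z_n^J-R\hat Z)/\|a\|_1\to0$. Also, $\|a\|_1/|Z_n^J|$ is tight by Lemmas 3.1, 4.1 and 4.2. Hence $Z_n^J\approx R\hat Z$.

The variable $\hat Z$ does not involve $\xi'$, and the factors of $R$ involve distinct layers of $\xi'$. We integrate $\chi(Z_n^J)$ over $\xi'$ and compare with the case $t=1$. This yields
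$$|\mathbb E_J\chi(Z_n)|-\prod_{i\le t}|\mathbb E_{j_i}\chi(Z_n)|\to0.\tag{4.5}$$

It remains to bound one factor. We claim that for each $\lambda$ there is $c_\lambda>0$ such that
$$\Big|\mathbb E\chi\Big(\sum_iz_i\xi_i\Big)\Big|\le1-c_\lambda\qquad\text{whenever }\|z\|_\infty=1,\ \|z\|_{1/2}\le\lambda.\tag{4.6}$$
Arranged by decreasing modulus, these sequences form a compact subset of $\ell^1$. Each sum has a density, so the expectation is continuous in $z$. It is therefore enough to check that $\chi$ of the sum is not almost surely constant.

In the complex case this follows from the existence of a density. In the real case, choose $u>0$ such that $\{\xi>u\}$ and $\{\xi<-u\}$ both have positive probability. Choose $L$ with $\mathbb E|\sum_{i>L}z_i\xi_i|<u$. The sum of the first $L$ terms is greater than $u$ with positive probability, and less than $-u$ with positive probability. By independence, the full sum takes both signs. This proves (4.6).

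Fix $\varepsilon>0$. By Lemma 4.1 and shift invariance, there is $\lambda$ such that each event $\{\|a_{j_i,n}\|_{1/2}>\lambda\|a_{j_i,n}\|_\infty\}$ has $\mathbf P$-probability at most $\varepsilon$. With probability at least $1-2\varepsilon$, the bound (4.6) thus applies to half of the factors in (4.5). Letting $\ell\to\infty$, we get
$$\mathbf E\,\big|\mathbb E[\chi(Z_n)\mid n]\big|\le2\varepsilon+(1-c_\lambda)^{t/2}.$$
Let $t\to\infty$ and then $\varepsilon\to0$. The ultrafilter was arbitrary, so $N^{-2}\sum_{n\le N}n\,|\mathbb E\chi(Z_n)|\to0$. This is convergence in density. ∎

### 4.6. Proof of Theorem 2.5

In this section $n$ is deterministic, and limits are in probability and in density. We have $|m|<1$, and $w$ is a probability. Its time marginal is aperiodic with finite mean $\mu$. By (3.8) and the renewal theorem, $\sigma^2\Phi_h(2)\to1/\mu$.

**Step 1: a positive martingale.** Put
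$$V_n=\|F_n\|_2^2,\qquad Y_n=\mu^{-1}\sum_{j\ge0}|m|^{2j}\|F_nP^j\|_2^2,$$
so that $cV_n\le Y_n\le CV_n$. The terms of (3.7) are conditionally orthogonal. Hence
$$\mathbb E[V_{n+h}\mid\mathcal F_{n-1}]=\sum_{j<h}|m|^{2j}\|F_nP^j\|_2^2\,\sigma^2\Phi_{h-j}(2)+|m|^{2h}\|F_nP^h\|_2^2=(1+O(\varepsilon_h))Y_n,\tag{4.7}$$
with deterministic $\varepsilon_h\to0$. Letting $h\to\infty$ shows that $R_n=Y_{n+1}/Y_n$ has conditional mean $1$ given $\mathcal F_{n-1}$.

Since $\mathbb E\log Y_N=o(N)$, we have $\sum_{n\le N}\mathbb E(R_n-1-\log R_n)=o(N)$. Hence $\mathbb E|\log R_n|\to0$ in the Cesàro sense, and $R_n\to1$.

**Step 2: delocalization.** Let $x$ maximize $|F_n|$. As a function of $\xi(n,x)$ alone, $Y_{n+1}$ has the form $c'M_n^2|\xi(n,x)-z|^2+z'$, with a constant $c'>0$. By (A),
$$\mathbb P(|R_n-1|\le\varepsilon\mid\mathcal F_{n-1})\le C(\varepsilon Y_n/M_n^2)^{1/2}.$$
Therefore $M_n^2/Y_n\to0$.

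By finite range of dependence, the variance of $V_{n+h}$ given $\mathcal F_{n-1}$ is at most $C_h\|F_n\|_4^4\le C_hM_n^2V_n$. Combining this with (4.7) and $Y_{n+h}/Y_n\to1$, and letting $h\to\infty$, gives $V_n/Y_n\to1$.

If $\mathbb K=\mathbb C$, apply the same argument to $V_n'=\sum_xF_n(x)^2$. In (3.8), $|m|^2$ is replaced by $m^2$, and $\sigma^2$ by $\mathbb E(\xi-m)^2$. By (A), the latter has modulus less than $\sigma^2$. The renewal measure then has total variation less than $1$, so the analogue of (4.7) is $O(\varepsilon_h)Y_n$. We obtain $V_n'/Y_n\to0$.

**Step 3: the limit law.** Put $\zeta_n=Z_n/\sqrt{Y_n}$. Then
$$\zeta_n=mR_{n-1}^{-1/2}\zeta_{n-1}+e_n,\qquad e_n=Y_n^{-1/2}\sum_xF_n(x)(\xi(n,x)-m).$$
By Step 2 and Lyapunov's theorem, the law of $e_n$ given $\mathcal F_{n-1}$ converges to the centered Gaussian law of variance $\sigma^2$. This law is rotation invariant if $\mathbb K=\mathbb C$.

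For $\lambda\ge1$,
$$\log\frac{\lambda+|\zeta_n|}{\lambda+|\zeta_{n-1}|}\le|\log R_{n-1}|+\frac{|e_n|}{\lambda}-\frac{1-|m|}2\,1_{\{|\zeta_{n-1}|>\lambda\}}.$$
Taking expectations and summing gives
$$\limsup_{N\to\infty}\frac1N\sum_{n\le N}\mathbb P(|\zeta_n|>\lambda)\le C/\lambda.$$
Consequently, for fixed $h$,
$$\zeta_n-\sum_{j<h}m^je_{n-j}-m^h\zeta_{n-h}\to0.$$
The variables $e_{n-j}$, $j<h$, are asymptotically independent and Gaussian. The term $m^h\zeta_{n-h}$ is negligible as $h\to\infty$, by the preceding bound. So $\zeta_n$ converges in law to the Gaussian law of variance $\sigma^2/(1-|m|^2)$. Since $V_n/Y_n\to1$, undoing the normalization $\gamma=0$ gives the theorem. ∎
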